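\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{known}[definition]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Riem}{\mathrm{Rm}}
\newcommand{\nh}{\nabla^{\mathrm h}}
\newcommand{\nv}{\nabla^{\mathrm v}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\title{Regularity and Rigidity of Asymptotically Hyperbolic\\ CAT(0) Spaces}
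\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of an asymptotically hyperbolic geometry from the renormalized lengths of its geodesics, without assuming that its interior is a manifold. We only require non-positive curvature in the sense of Alexandrov and extendibility of geodesics. In every dimension, we prove that such a space is a smooth Riemannian manifold if and only if its scattering relation is a smooth map, and that each derivative of the curvature is bounded in terms of finitely many derivatives of this map. The proof controls the vertical Fourier tail of first integrals of a Lipschitz metric, and then uses the eikonal equation to turn smoothness in the direction into smoothness in the position.

It follows that a simply connected, non-positively curved asymptotically hyperbolic manifold is determined by its renormalized distances among all geodesically complete CAT(0) spaces with the same end. The determination is stable in the Gromov--Hausdorff sense under uniformly small errors in the data. It is H\"older stable under a bound on the data alone, with no a priori bound on the unknown metric.
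\end{abstract}

\tableofcontents

\section{Introduction}

We consider the non-linear problem whose linearization is tensor tomography on asymptotically hyperbolic (AH) manifolds. Near its boundary at infinity $\Sigma$, an AH metric has the form $(d\rho^2+h_\rho)/\rho^2$. A geodesic joining $p,q\in\Sigma$ has infinite length, but subtracting the divergent part leaves a number $D(p,q)$, the \emph{renormalized distance}. One asks whether $D$ determines the geometry, whether it does so stably, and which functions $D$ occur. The problem was posed in this form in \cite{GGSU}, and uniqueness results can be found in \cite{Lef,HM}. It also arises in the AdS/CFT correspondence, where one wants to know when boundary data come from a smooth bulk geometry \cite{CQST,Li}. For the linearization at the Poincar\'e disk, Eptaminitakis, Monard and Zou \cite{EMZ} have characterized the range and given inversion formulas.

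The compact counterpart is Michel's boundary rigidity problem \cite{Mic}. Smooth simple metrics of non-positive curvature are determined by their boundary distances among smooth simple metrics, by \cite{Cro,PU} in dimension two and \cite{SUV} in higher dimensions. See \cite{TT,LG,Yi} for recent progress on smooth metrics. The H\"older stability estimate of Stefanov and Uhlmann \cite{SU} is conditional: the unknown metric must be bounded in a high $C^k$ norm and must already be close to the reference metric. Neither assumption is a condition on the data. A Gromov--Hausdorff stability theorem without such bounds was proved by Ivanov \cite{Iva} for Euclidean domains.

Much less is known when the unknown space may be singular. Bourdon \cite{Bou} showed that a rank one symmetric space is recognized inside any CAT$(-1)$ space from its cross ratio at infinity, and finite CAT(0) cube complexes are boundary rigid in a combinatorial sense \cite{CC}. Both results depend on the special structure of the model. To our knowledge, there has been no corresponding result for a general non-positively curved metric in dimension $n\ge3$. The present article obtains one from a regularity theory for the inverse problem.

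\medskip
$\bullet$ We first show that non-positive curvature cannot hide a singularity. Consider a CAT(0) space with extendible geodesics which is a smooth AH manifold near infinity. Its interior need not be a manifold, or even locally compact. Theorem~\ref{thm:reg} states that it is a $C^\infty$ Riemannian manifold exactly when its scattering relation is a $C^\infty$ map. Theorem~\ref{thm:apriori} gives the corresponding a priori estimates. For comparison, synthetic hypotheses such as non-branching lead to a continuous Riemannian metric \cite{Ber,KKK}; here the data supply all further derivatives.

\medskip
$\bullet$ We then deduce rigidity among CAT(0) spaces (Theorem~\ref{thm:rigid}), a closedness property of the range of the non-linear problem (Corollary~\ref{cor:range}), and stability with no a priori bound on the unknown interior (Theorem~\ref{thm:stable}).

\medskip
As in \cite{EMZ}, the central objects are first integrals of the geodesic flow with controlled vertical Fourier content. There the control is fiberwise holomorphicity, which is special to surfaces. Here it is the decay of the Fourier tail, which makes sense in all dimensions. We obtain it from the frequency-localized Pestov identity. That identity and the idea of iterating it over the degree go back to \cite{GK,PSU}, and they were used for linear stability estimates in \cite{PS}. Their constants do not depend on the metric, so we can apply them to the \emph{unknown} geometry once we have shown that it is Lipschitz. For that step we use the representation of a space by boundary distance functions, as in \cite{Gro}.

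We do not settle Michel's conjecture for general simple metrics: the sign of the curvature is used throughout. We also assume that the metric is smooth and given near infinity. It would be interesting to remove that assumption, to allow trapped geodesics, and to find the sharp number of derivatives in Theorem~\ref{thm:apriori}.

\section{Statement of the main results}

\subsection{AH ends and their fillings}\label{sec:ends}

Let $n\ge2$ and let $\Sigma$ be a closed connected manifold of dimension $n-1$. An \emph{AH end} is the manifold $E=(0,\rho_0)\times\Sigma$ with a metric $g=(d\rho^2+h_\rho)/\rho^2$, where $h_\rho$, $0\le\rho\le\rho_0$, is a smooth family of metrics on $\Sigma$. We put $r=\log(\rho_0/\rho)\in(0,\infty)$ and write points of $E$ as $(r,y)$. We take $\rho_0$ so small that
\begin{equation}\label{eq:hess}
 \Hess r\ge c\,(g-dr^2)\quad\text{on }E,\quad\text{for some }c>0 .
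\end{equation}
The end $E$ is fixed throughout.

\begin{definition}
A \emph{filling} of $E$ is a complete CAT(0) space $(Z,d)$ in which every geodesic segment extends to a line, together with a locally isometric identification of $E$ with an open subset of $Z$. We require that $Z\setminus E$ be bounded and that $r$, extended by zero, be continuous on $Z$. We write $Z_a=\{r\le a\}$.
\end{definition}

A filling is \emph{smooth} if it is a $C^\infty$ Riemannian manifold. Every simply connected AH manifold of non-positive curvature is a smooth filling of its end. For a singular example, scale any metric $h$ on $\Sigma$ until it is CAT(1) and take the cone $ds^2+\sinh^2\!s\;h$. This cone is usually not a topological manifold.

\paragraph{The data.} Both ends of a line in $Z$ go to infinity in $E$ (see Section~\ref{sec:prelim}). We recall their behavior from \cite[Section 2]{GGSU}. Near $\Sigma$, a unit speed geodesic $\gamma$ is a smooth graph $y=p+O(\rho^2)$, and the component of $\dot\gamma^\flat$ tangent to $\Sigma$ has a limit $\eta\in T_p^*\Sigma$. The pairs $(p,\eta)\in\G:=T^*\Sigma$ smoothly parametrize the incoming geodesics, and also the outgoing ones. The \emph{scattering relation} of $Z$ is the subset of $\G\times\G$ formed by the incoming and outgoing data of all oriented lines. Since geodesics may branch, it need not be a graph. The \emph{renormalized distance} is
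\[
 D_Z(p,q)=\lim_{t\to\infty}\big[d\big((t,p),(t,q)\big)-2t\big],\qquad p\ne q\in\Sigma .
\]
For smooth fillings this is the function defined in \cite{GGSU}, up to an additive constant.

\subsection{Regularity and a priori estimates}

\begin{theorem}[Regularity]\label{thm:reg}
For a filling $Z$ the following are equivalent.
\begin{enumerate}[(i)]
\item $Z$ is a smooth Riemannian manifold.
\item The scattering relation of $Z$ is the graph of a smooth map $\Sc_Z\colon\G\to\G$.
\item Off the diagonal, $D_Z$ is smooth and its mixed Hessian $d_pd_qD_Z$ is non-degenerate.
\end{enumerate}
\end{theorem}

Let $\G_0\subset\G$ be the compact set of incoming data whose geodesic reaches $\{r=1\}$. It depends only on $E$. Fix a metric on $\G$ and an embedding of $\G$ in a Euclidean space, and let $\|\Sc_Z\|_N$ be the supremum over $\G_0$ of the derivatives of $\Sc_Z$ of order at most $N$.

\begin{theorem}[A priori estimates]\label{thm:apriori}
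For every $k\ge0$ there is $N=N(n,k)$ with the following property. For every $A>0$ there is $C=C(E,k,A)$ such that each smooth filling with $\|\Sc_Z\|_N\le A$ satisfies
\[
 \sup_Z|\nabla^k\Riem|\le C .
\]
\end{theorem}

In particular, the scattering map yields a lower bound on the curvature, although only the upper bound $0$ is assumed.

\begin{remark}
Without extendibility one could attach a segment to $Z$ and leave the data unchanged. Without the CAT(0) condition one could pull back the Hamiltonian by a homogeneous symplectomorphism which is close to the identity and supported over a small ball. This gives Finsler metrics with the same data.
\end{remark}

\subsection{Rigidity, range and stability}

\begin{theorem}[Rigidity among CAT(0) spaces]\label{thm:rigid}
Let $Z^0$ be a smooth filling and let $Z$ be any filling with $D_Z=D_{Z^0}$. Then there is an isometry $Z^0\to Z$ which is the identity on $E$.
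\end{theorem}

The next statement says that regular data are realized exactly by a smooth metric as soon as they are realized approximately by CAT(0) spaces.

\begin{corollary}[Closedness of the range]\label{cor:range}
Let $D$ be a smooth function on $\{p\ne q\}\subset\Sigma\times\Sigma$ with non-degenerate mixed Hessian. Then $D$ is the renormalized distance of a smooth filling if and only if it is a pointwise limit of renormalized distances of fillings.
\end{corollary}

\begin{theorem}[Stability]\label{thm:stable}
Let $(Z^0,g_0)$ be a smooth filling. For any filling $Z$ put $e(Z)=\sup|D_Z-D_{Z^0}|$.
\begin{enumerate}[(a)]
\item For every $\epsilon>0$ there is $e_0>0$ such that, if $e(Z)\le e_0$, then the Gromov--Hausdorff distance between $Z_3$ and $Z^0_3$ is at most $\epsilon$.
\item For every $\mu\in(0,1)$ there is $N$, and for every $A>0$ there are $e_0,C>0$, with the following property. If $(Z,g)$ is a smooth filling with $\|\Sc_Z\|_N\le A$ and $e(Z)\le e_0$, then
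\[
 \|\psi^*g-g_0\|_{C^2(Z^0_3)}\le C\,e(Z)^\mu
\]
for some diffeomorphism $\psi\colon Z^0_3\to Z_3$ fixing $\{r=3\}$ pointwise.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:reg}, all the hypotheses on the filling $Z$ in part (b), including its smoothness, are hypotheses on its data.

\paragraph{Outline.} Section~\ref{sec:regproof} proves Theorems~\ref{thm:reg} and~\ref{thm:apriori}. We move the data to a compact hypersurface in Section~\ref{sec:prelim}, construct a Lipschitz Riemannian metric in Section~\ref{sec:lip}, and show in Section~\ref{sec:curv} that its curvature is a non-positive measure. Section~\ref{sec:fourier} gives smoothness in the direction, and Section~\ref{sec:eik} gives smoothness in the position. Section~\ref{sec:rigproof} proves the remaining statements. Appendix~\ref{app} records the results quoted from the literature.

\section{Proofs of the regularity results}\label{sec:regproof}

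\subsection{Preliminaries}\label{sec:prelim}

Let $Z$ be a filling. Along a unit speed geodesic the function $r$ is continuous and non-negative, and by \eqref{eq:hess}
\begin{equation}\label{eq:rconv}
 \ddot r\ge c\,(1-\dot r^2)\qquad\text{wherever }r>0 .
\end{equation}
Hence $r$ is convex and $1$-Lipschitz on $Z$. The sets $Z_a$ are convex and bounded, so $r\to\infty$ at both ends of every line.

Put $Y=\{r=3\}$ and $\delta=\delta_Z=d|_{Y\times Y}$. A \emph{chord} is a segment with distinct endpoints on $Y$. By \eqref{eq:rconv}, chords are transversal to $Y$, and for chords of length at least $1$ the angle is bounded below in terms of $E$. Every segment in $Z_3$ extends to a chord, so the diameter of $Z_3$ is at most the intrinsic diameter of $Y$. If $w$ is the initial unit vector of the chord from $p$ to $q$, the first variation formula gives
\begin{equation}\label{eq:firstvar}
 d_p\delta(p,q)=-w^\flat|_{T_pY}.
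\end{equation}

\begin{lemma}\label{lem:data}
Let $Z$ and $Z'$ be fillings.
\begin{enumerate}[(a)]
\item Every line of $Z$ has distinct endpoints in $\Sigma$, and any two distinct points of $\Sigma$ are joined by a line.
\item $\sup|D_Z-D_{Z'}|=\sup|\delta_Z-\delta_{Z'}|$.
\item In Theorem~\ref{thm:reg}, (i) implies (iii), and (iii) implies (ii).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On a curve $y=p+O(\rho^2)$, the point at height $r=t$ is at distance $O(e^{-t})$ from $(t,p)$. So the two ends of a line cannot have the same endpoint. For a curve with two such ends, at $p$ and $q$, define the renormalized length as the limit of its length in $Z_t$ minus $2t$. This is at least $D_Z(p,q)$, with equality for lines.

By \eqref{eq:rconv}, a geodesic arc in $\{r\ge m\}$, $m\geq1$, satisfies $r\ge m+|t-t_0|-C$ for some $t_0$. Its projection to $\Sigma$ has speed $O(e^{-r})$, and therefore has length $O(e^{-m})$. It follows that for $p\ne q$ the segments from $(t,p)$ to $(t,q)$ all meet a fixed $Z_R$. As $t\to\infty$ along a sequence, their two crossing vectors at $\{r=R+1\}$ converge. The inner parts then converge by convexity of $d$, and the outer parts by continuity of the geodesic flow of $E$. The limit is a line, and the bound $O(e^{-m})$ shows that its endpoints are $p$ and $q$.

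(b) Suppose that a line of $Z$ from $p$ to $q$ contains the chord from $x$ to $x'$. Replacing this chord by the chord of $Z'$ gives
\[
 D_{Z'}(p,q)-D_Z(p,q)\le\delta_{Z'}(x,x')-\delta_Z(x,x').
\]
Every chord lies on a line. A line containing no chord lies in $E$, and is then also a line of $Z'$. The claim follows from (a) and the symmetry between $Z$ and $Z'$.

(c) Suppose that $D=D_Z$ is smooth off the diagonal, and consider a line with data $(p,\eta)$ and $(q,\eta')$. In coordinates near $p$, replace its incoming end $y(\rho)$ by $y(\rho)+\chi(\rho)a$, where $a\in\R^{n-1}$ is small and $\chi$ is a cutoff equal to $1$ near $\rho=0$. The length element is $(1+h_\rho(y',y'))^{1/2}d\rho/\rho$. Thus the renormalized length is smooth in $a$, with differential $-\eta$ at $a=0$. It is at least $D(p+a,q)$, with equality at $a=0$. Arguing in the same way at $q$, we get
\begin{equation}\label{eq:gen}
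 \eta=-d_pD(p,q),\qquad \eta'=d_qD(p,q).
\end{equation}

Assume (i). Then $Z$ is a non-trapping AH manifold of non-positive curvature, hence simple in the sense of \cite{GGSU}. By \cite[Sections 2 and 5]{GGSU}, both $\Sc_Z$ and $D$ are smooth. By \eqref{eq:gen}, the map $q\mapsto-d_pD(p,q)$ has a smooth left inverse. This gives (iii).

Assume (iii). The same map is now a local diffeomorphism $\Sigma\setminus\{p\}\to T_p^*\Sigma$. It is proper. Otherwise there would be lines from $p$ to $q_j\to p$ with bounded incoming data. They would all meet a fixed $Z_R$, and as in (a) a subsequence would converge to a line from $p$ to $p$. So the map is a covering of a vector space by a connected manifold, that is, a diffeomorphism. Now \eqref{eq:gen} gives (ii).
\end{proof}

\emph{For the rest of Section~\ref{sec:regproof} we assume condition (ii).} We call a quantity \emph{controlled} if it is bounded in terms of $E$ and an upper bound for $\|\Sc_Z\|_N$, where $N$ depends only on $n$ and on the orders of differentiation involved. All constants $C$, and those implicit in $O(\cdot)$, are controlled. From now on $p,q$ denote points of $Y$.

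\begin{lemma}\label{lem:chords}
Each strictly inward unit vector $w$ at $Y$ is the initial vector of exactly one chord, and the endpoint $q(w)$ of this chord is smooth in $w$. Off the diagonal, $\delta$ is smooth with non-degenerate mixed Hessian. The derivatives of $q$ on any fixed compact set, and those of $\delta$ on $\{\delta\ge1\}$, are controlled.
\end{lemma}

\begin{proof}
The geodesic flow of $E$ identifies the strictly inward vectors at $Y$ diffeomorphically with an open subset of $\G$, and likewise the strictly outward ones. By (ii), the initial vector of a chord therefore determines its final vector smoothly. The endpoints in turn determine the chord. The derivatives of $q$ are controlled because chords whose datum lies outside $\G_0$ stay in $\{r>1\}$.

For vectors $w,w'$ at the same point, with chords of lengths $\ell,\ell'$, inequality \eqref{eq:cos} gives $d(q(w),q(w'))\ge\sqrt{\ell\ell'}\,|w-w'|$. Hence $(p,w)\mapsto(p,q(w))$ is a diffeomorphism onto $\{p\neq q\}$, and its inverse is controlled on $\{\delta\ge1\}$. The claims on $\delta$ follow from \eqref{eq:firstvar}.
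\end{proof}

\subsection{The Lipschitz Riemannian structure}\label{sec:lip}

For $x\in Z_2$ and $p\in Y$ put $b(x,p)=b_p(x)=d(x,p)\ge1$. Let $w(x,p)$ and $q(x,p)$ be the initial vector and the endpoint of the chord from $p$ through $x$.

\begin{lemma}\label{lem:C11}\phantom{a}
\begin{enumerate}[(a)]
\item The maps $w$ and $q$ are Lipschitz on $Z_2\times Y$ with controlled constants, and
\begin{equation}\label{eq:dpb}
 d_pb(x,p)=(d_p\delta)(p,q(x,p)).
\end{equation}
\item If $\gamma$ is a unit speed geodesic in $Z_2$, then $f=b_p\circ\gamma$ is $C^{1,1}$ and $0\le f''\le C(1-f'^2)$ a.e.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:cos},
\begin{equation}\label{eq:wlip}
 |w(x,p)-w(x',p)|^2\le d(x,x')^2-\big(b_p(x)-b_p(x')\big)^2 .
\end{equation}
Fix $x$ and $p$, let $q=q(x,p)$, and let $\hat p$ be the point of the chord at distance $1/4$ from $p$. For $z\in Y$,
\begin{equation}\label{eq:barriers}
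 \delta(z,q)-b_q(x)\ \le\ b_z(x)\ \le\ d(x,\hat p)+d(\hat p,z),
\end{equation}
with equality at $z=p$. On a fixed neighborhood of $p$, both outer functions are smooth with controlled second derivatives. Hence $b(x,\cdot)$ has controlled $C^{1,1}$ norm, and \eqref{eq:dpb} holds. By \eqref{eq:firstvar} and uniform transversality, $w$ is Lipschitz in $p$. Lemma~\ref{lem:chords} then shows that $q$ is Lipschitz.

(b) Let $x,x'\in Z_2$, $q=q(x,p)$ and $q'=q(x',p)$. The function $z\mapsto b_p(x')+b_z(x')-\delta(p,z)$ on $Y$ is non-negative, has a controlled bound, and vanishes at $q'$. By (a), it has controlled $C^{1,1}$ norm near $q'$. Therefore
\begin{equation}\label{eq:excess}
 b_p(x')+b_q(x')-\delta(p,q)\le C\,d(q,q')^2\le C\,|w(x,p)-w(x',p)|^2 .
\end{equation}
Take $x=\gamma(s)$ and add the inequalities for $x'=\gamma(s\pm t)$. The left side of \eqref{eq:excess} vanishes at $x'=x$, and both $b_p$ and $b_q$ are convex. With \eqref{eq:wlip} we obtain
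\[
 0\le f(s+t)+f(s-t)-2f(s)\le C\sum_\pm\Big(t^2-\big(f(s\pm t)-f(s)\big)^2\Big).
\]
So $f$ is $C^{1,1}$. Dividing by $t^2$ and letting $t\to0$ gives the claim.
\end{proof}

Put $\Omega=\{r<2\}$. Let $\Psi(p,q,t)$ be the point at distance $t$ from $p$ on the chord from $p$ to $q$, and let $\mathcal O$ be the open set of $(p,q,t)$ for which this point lies in $\Omega$. By convexity of $d$, the map $\Psi$ is Lipschitz. Lemma~\ref{lem:C11}(a) then shows that
\begin{equation}\label{eq:bilip}
 \mathcal O\ni(p,q,t)\longmapsto(\Psi(p,q,t),p)\in\Omega\times Y\quad\text{is bi-Lipschitz and onto.}
\end{equation}
Fixing $p$, we see that $\Omega$ is a topological $n$-manifold.

\begin{proposition}\label{prop:lip}
The space $\Omega$ has a $C^{1,1}$ atlas and a locally Lipschitz Riemannian metric $g$ inducing $d$, with the following properties.
\begin{enumerate}[(a)]
\item For $x_0\in Z_{3/2}$ there are $p_1,\dots,p_n\in Y$ such that the functions $y^i=b_{p_i}-b_{p_i}(x_0)$ form a chart onto a ball of radius $1/C$. In this chart $\frac12\le(g_{ij})\le2$, and the Lipschitz norm of $g$ and the $C^{1,1}$ norm of $b$ in $(y,p)$ are controlled.
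\item The gradient $V(x,p)=\nabla b_p(x)$ has length one, and $V(x,\cdot)$ is a bi-Lipschitz map of $Y$ onto the unit sphere $S_x$, with controlled constants.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\Phi\colon\Omega\to C(Y)$ by $\Phi(x)=b(x,\cdot)$. Since segments extend to chords, $\Phi$ is an isometric embedding for the supremum norm. By Lemma~\ref{lem:C11}(b), every constant speed geodesic $\gamma$ in $\Omega$ has a velocity $v\in C(Y)$ at $t=0$, and
\begin{equation}\label{eq:taylor}
 \|\Phi(\gamma(t))-\Phi(\gamma(0))-tv\|\le Ct^2\|v\|^2 .
\end{equation}
Let $T_x\subset C(Y)$ be the set of velocities of geodesics through $x$. It is invariant under multiplication by real numbers.

\emph{Step 1: $T_x$ is Euclidean.} The unit vectors of $T_x$ are the velocities $V(x,p)$ of the chords from $p\in Y$ through $x$. Convexity of $d$, applied to the segments from $x$ to $p$ and $p'$, gives
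\begin{equation}\label{eq:Vlip}
 \|V(x,p)-V(x,p')\|\le2\,d(p,p').
\end{equation}
In particular $T_x$ is closed. Let $\gamma,\gamma'$ have velocities $v,v'\in T_x$, and let $m_t$ be the midpoint of $\gamma(t)$ and $\gamma'(t)$. By \eqref{eq:taylor}, the vector $\Phi(m_t)-\Phi(x)$ is within $O(t^2)$ both of $t(v+v')/2$ and of $T_x$. So $T_x$ is a linear space. Its unit sphere is a Lipschitz image of $Y$, hence $\dim T_x\le n$. The CAT(0) midpoint inequality gives, as $t\to0$,
\[
 \|v+v'\|^2+\|v-v'\|^2\le2\|v\|^2+2\|v'\|^2 .
\]
Applying this to the pair $v\pm v'$ gives the reverse inequality, so the norm of $T_x$ is Euclidean. Evaluation at $p$ has norm at most one and equals $1$ on $V(x,p)$. Hence $v(p)=\langle v,V(x,p)\rangle$ for $v\in T_x$.

\emph{Step 2: charts.} Fix $x_0\in\Omega$ and $\epsilon>0$ such that the $3\epsilon$-ball about $x_0$ lies in $\Omega$. Choose $p_1,\dots,p_k$ such that the vectors $V(x_0,p_i)$ are an orthonormal basis of $T_{x_0}$. Evaluation at these points is a map $\pi\colon C(Y)\to\R^k$ which is isometric on $T_{x_0}$. Put $y=\pi(\Phi-\Phi(x_0))$.

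Let $d(x,x_0)\le\epsilon$ and let $v\in T_x$ be the velocity of a unit speed geodesic $\gamma$. Then $\epsilon v=\Phi(\gamma(\epsilon))-\Phi(x)+O(\epsilon^2)$, and both $\Phi(\gamma(\epsilon))$ and $\Phi(x)$ are within $O(\epsilon^2)$ of $\Phi(x_0)+T_{x_0}$. So $v$ is within $O(\epsilon)$ of $T_{x_0}$, and $|\pi v|=1+O(\epsilon)$. By \eqref{eq:taylor},
\[
 |y(x)-y(x')|=(1+O(\epsilon))\,d(x,x')
\]
on the $\epsilon$-ball about $x_0$. Take $\epsilon$ small. Invariance of domain gives $k=n$ and shows that the image of $y$ contains the ball of radius $\epsilon/2$.

With $L_x=(\pi|_{T_x})^{-1}$, inequality \eqref{eq:taylor} yields
\[
 \Phi(x')=\Phi(x)+L_x\big(y(x')-y(x)\big)+O\big(|y(x')-y(x)|^2\big).
\]
Thus $\Phi\circ y^{-1}$ has controlled $C^{1,1}$ norm on the ball of radius $\epsilon/4$. In particular the transition maps are $C^{1,1}$, and $g_x(a,a)=\|L_xa\|^2$ defines a Lipschitz Riemannian metric. As $\Phi$ is isometric, $g$ and $d$ assign the same lengths to Lipschitz curves. By Step 1, $\nabla b_p=V(\cdot,p)$. The joint $C^{1,1}$ bound on $b$ now follows from \eqref{eq:Vlip} and Lemma~\ref{lem:C11}(a).

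\emph{Step 3: the lower bound in (b).} Along the chord from $p'$ through $x$, let $f$ be the restriction of $b_p$ and put
\[
 \theta=1-f'=\tfrac12|V(\cdot,p)-V(\cdot,p')|^2 .
\]
Lemma~\ref{lem:C11}(b) gives $\theta'\ge-C\theta$. Choose a point $x_1\in\Omega$ of the chord, preceding $x$, at which $r\ge3/2$ and $\dot r\le0$. Then $\theta(x_1)\le C\theta(x)$. Geodesics followed backwards from vectors at $x_1$ close to $V(x_1,p')$ stay in $E$ and meet $Y$ uniformly transversally. Hence $d(p,p')^2\le C\theta(x_1)\le C\theta(x)$.
\end{proof}

By Lemma~\ref{lem:C11}(b), this atlas is $C^{1,1}$ compatible with that of $E$. In the next two sections we use an auxiliary $C^\infty$ structure on $\Omega$ which is $C^{1,1}$ compatible with it. To obtain one, take a $C^1$ diffeomorphism onto a smooth manifold, given by Whitney's theorem, and approximate it by a locally $C^{1,1}$ diffeomorphism.

\subsection{The curvature is a non-positive measure}\label{sec:curv}

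The Christoffel symbols of $g$ are locally bounded. After one integration by parts, the pairing $\langle\Riem,\Theta\rangle=\int\Riem_{ijkl}\Theta^{ijkl}\,dV_g$ therefore makes sense for compactly supported Lipschitz tensors $\Theta$. It is continuous when $g$ and $\Theta$ converge uniformly and their first derivatives converge boundedly a.e., as happens under mollification. Our convention is that $\Riem(a,v,v,a)$ has the sign of the sectional curvature.

\begin{proposition}\label{prop:curv}
On $\Omega$ we have $\Riem=\mathcal R\,m$, where $m$ is a positive Radon measure and $\mathcal R(x)$ is, for $m$-a.e.\ $x$, an algebraic curvature tensor with non-positive sectional curvatures.
\end{proposition}

\begin{proof}
Let $U=\nabla V$ be the Hessian of $b_p$. It is locally bounded, and almost everywhere it is symmetric with $UV=0$.

\emph{Step 1: Jacobi fields.} By Rademacher's theorem and \eqref{eq:bilip}, for a.e.\ $(p,q)$ the maps $\Psi$, $g$ and $db$ are differentiable at the points corresponding to $(p,q,t)$, for a.e.\ $t$. Moreover $\partial_t\Psi=V(\Psi,p)$ is locally Lipschitz. So for a.e.\ $(p,q)$ the derivatives of $\Psi$ in $(p,q)$ are locally Lipschitz in $t$, after modification on a null set, and they satisfy the differentiated equation. Fix such a pair $(p,q)$. We work in a parallel orthonormal frame along the chord; note that $V$ is parallel.

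For $\alpha\in T_pY$ and $\beta\in T_qY$, the field $K_0=d\Psi(\alpha,\beta,0)$ satisfies $K_0'=UK_0+P$, where $P=d_pV(\alpha)\perp V$. Hence $\kappa=\langle K_0,V\rangle$ is constant. The normal part $K=K_0-\kappa V$ is the variation field of a family of geodesics $t\mapsto\Psi(p_s,q_s,t-\kappa s)$. By convexity of $d$, the function $|K|$ is convex.

Put $J\beta=d\Psi(0,\beta,0)$. This field is normal because $b_p(\Psi)=t$. We have $J'=UJ$, and $J\colon T_qY\to V^\perp$ has a bounded inverse by \eqref{eq:bilip}. Substituting $x=\Psi(p,q,t)$ in \eqref{eq:dpb} and differentiating in $q$ gives
\[
 \langle P,J\beta\rangle=d_pd_q\delta(\alpha,\beta).
\]
The right side is independent of $t$, so $P'=-UP$. It is also non-degenerate, so $(\alpha,\beta)\mapsto(K,P)$ is injective. Counting dimensions, we conclude that $|K|$ is convex for \emph{every} normal solution of
\begin{equation}\label{eq:jacobi}
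 K'=UK+P,\qquad P'=-UP .
\end{equation}

\emph{Step 2: a Riccati inequality.} For each such solution, $\frac12(|K|^2)'=\langle UK+P,K\rangle$ is non-decreasing. Taking $K=J\beta$ shows that $U$ has locally bounded variation. So $\nu=U'+U^2$ is a matrix-valued measure along the chord, and \eqref{eq:jacobi} gives
\[
 0\le\tfrac12(|K|^2)''=\langle\nu K,K\rangle+|UK+P|^2\,dt .
\]
Taking $K=J\beta$ again shows that the singular part of $\nu$ is non-negative. Outside a single null set of times, the inequality between the densities holds for a countable dense set of solutions, and hence for all solutions. At any such time we can prescribe $K$ freely and take $P=-UK$. Thus $\nu\ge0$. Equivalently, for compactly supported Lipschitz fields $W$ along the chord,
\begin{equation}\label{eq:riccati}
 \int\big(2\langle UW,W'\rangle-|UW|^2\big)\,dt\le0 .
\end{equation}

\emph{Step 3: conclusion.} For a smooth metric and smooth fields $V,W$, with $W$ compactly supported, integration by parts gives
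\begin{align*}
 \langle\Riem,W\otimes V\otimes V\otimes W\rangle=\int\Big(&\langle\nabla_WV,\nabla_VW+(\dv V)W\rangle-\langle\nabla_{[W,V]}V,W\rangle\\
 &-\langle\nabla_VV,\nabla_WW+(\dv W)W\rangle\Big)dV_g .
\end{align*}
By mollification this holds for Lipschitz $g,V,W$. For $V=\nabla b_p$ the integrand is
\[
 2\langle UW,\nabla_VW\rangle+\langle UW,W\rangle\tr U-|UW|^2 .
\]
In the coordinates $(q,t)$ we have $dV_g=j\,dt\,dq$, with $j=|\det J|$ and $j'=j\tr U$. Apply \eqref{eq:riccati} to $\sqrt j\,W$ and integrate in $q$. We find that, for $p$ in a set of full measure,
\[
 \langle\Riem,W\otimes V\otimes V\otimes W\rangle\le0\qquad\text{for all }W .
\]
In a chart take $W=\sqrt\varphi\,a$, where $a$ is a constant vector and $0\le\varphi\in C_c^\infty$, so that $\sqrt\varphi$ is Lipschitz. It follows that $\Riem(a,V,V,a)$ is a non-positive measure.

Let $(a,p)$ range over a countable dense set of such pairs. By Proposition~\ref{prop:lip}(b), the vectors $V(x,p)$ are then dense in every $S_x$. Sectional curvatures determine a curvature tensor, so locally each component of $\Riem$ is a finite combination of these measures with Lipschitz coefficients. Hence $\Riem=\mathcal Rm$ for some $m$. For $m$-a.e.\ $x$ we have $\mathcal R(a,V,V,a)\le0$ for all pairs in the countable set, and density finishes the proof.
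\end{proof}

\subsection{Vertical Fourier analysis}\label{sec:fourier}

The unit sphere bundle $S\Omega$ is locally trivialized by Lipschitz orthonormal frames $e_i$. In such a frame the horizontal derivative $\nabla_i$ is $e_i$ plus an infinitesimal rotation of the fiber with bounded coefficients, and the geodesic vector field is $X=v^i\nabla_i$. We write $\nabla u$ for the full horizontal gradient, so that $|\nabla u|^2=|Xu|^2+|\nh u|^2$. Let $u=\sum_lu_l$ be the decomposition into vertical spherical harmonics. It commutes with each $\nabla_i$, and $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. Norms without a subscript are those of $L^2(S\Omega)$.

\begin{proposition}\label{prop:tail}
Let $u$ be a compactly supported Lipschitz function on $S\Omega$ and let $F=Xu$. Then
\[
 \|\nabla u_l\|\le\sqrt2\,\sum_{j>l}\sqrt{2j+n-1}\;\|F_j\|,\qquad l\ge1 .
\]
\end{proposition}

\begin{proof}
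The component $u_l$ corresponds to a compactly supported, trace-free, Lipschitz symmetric tensor. Mollify this tensor and the metric, take the trace-free part for the mollified metric, and apply \eqref{eq:pestov}. All terms converge. The curvature term tends to $\langle\Riem,\Theta\rangle$, where
\[
 \Theta(x)=\int_{S_x}\nv u_l\otimes v\otimes v\otimes\nv u_l\;dv .
\]
This is non-positive by Proposition~\ref{prop:curv}. With $a_l=\sqrt{2l+n-1}\,\|X_+u_l\|$, we obtain
\begin{equation}\label{eq:mono}
 (2l+n-3)\|X_-u_l\|^2+\|\nh u_l\|^2\le a_l^2 .
\end{equation}
In particular $\|\nabla u_l\|^2\le2a_l^2$. The equation $X_+u_{j-1}+X_-u_{j+1}=F_j$ and \eqref{eq:mono} give
\[
 a_{j-1}\le a_{j+1}+\sqrt{2j+n-1}\,\|F_j\| .
\]
Finally, $\sum_la_l^2/(2l+n-1)\le\|\nabla u\|^2<\infty$. So $\liminf a_l=0$ along the even integers and along the odd integers. Iterating the last inequality proves the claim.
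\end{proof}

\begin{corollary}\label{cor:vertical}
For every $x\in Z_1$ the map $V(x,\cdot)\colon Y\to S_x$ is a smooth diffeomorphism. Its derivatives of each order, and those of its inverse, are controlled.
\end{corollary}

\begin{proof}
Let $h(x,\cdot)$ be the inverse of $V(x,\cdot)$. Thus $h(x,v)$ is the point at which the geodesic through $(x,v)$ enters $Z_3$. Embed $Y$ in a Euclidean space and regard $h$ as vector-valued. By Proposition~\ref{prop:lip}, $h$ has controlled Lipschitz norm over $Z_{3/2}$. Differentiating $h(x,V(x,p))=p$ along $V$ and using $UV=0$ gives $Xh=0$ a.e.

Over $\{1\le r\le3/2\}$, the map $h$ is smooth with controlled derivatives. Indeed, near a vector with $\dot r\le0$, the backward geodesics stay in $E$ and meet $Y$ transversally, at the point $h$. Near a vector with $\dot r\ge0$, the forward geodesics stay in $E$ and meet $Y$ transversally with some velocity $w$. Then $h=q(-w)$, and Lemma~\ref{lem:chords} applies.

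Let $u=\chi(r)h$, where $\chi$ is smooth, $\chi=1$ for $r\le1$ and $\chi=0$ for $r\ge3/2$. Then $F=(X\chi)h$ satisfies $\|F_j\|\le C_kj^{-k}$ for every $k$. Proposition~\ref{prop:tail} gives $\|\nabla u_l\|\le C_kl^{-k}$ for every $k$.

Put $\varphi_l(x)=\|u_l(x,\cdot)\|_{L^2(S_x)}$, so that $|d\varphi_l|\le\|\nabla u_l(x,\cdot)\|_{L^2(S_x)}$. Fix $p$. For a large controlled constant $\Lambda$, we have $\dv(e^{\Lambda b_p}V)=e^{\Lambda b_p}(\Lambda+\tr U)\ge1$ on $Z_{3/2}$. Multiplying by $\varphi_l^2$ and integrating by parts yields
\[
 \|\varphi_l\|_{L^2(\Omega)}\le C\|d\varphi_l\|_{L^2(\Omega)}\le C_kl^{-k}.
\]
The Lipschitz norm of $\varphi_l$ is controlled independently of $l$. Averaging over a ball of small radius $\tau$ therefore gives $\varphi_l(x)\le C\tau+C_k\tau^{-n/2}l^{-k}$ on $Z_1$. Choose $\tau$ proportional to $l^{-2k/(n+2)}$. Since $k$ is arbitrary, the harmonics of $h(x,\cdot)$ decay faster than any power of $l$, uniformly in $x\in Z_1$. So $h(x,\cdot)$ is smooth with controlled derivatives. As it is bi-Lipschitz, the same holds for its inverse.
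\end{proof}

\subsection{The eikonal equation: proof of Theorems \ref{thm:reg} and \ref{thm:apriori}}\label{sec:eik}

Fix $x_0\in Z_{1/2}$ and a chart $y$ as in Proposition~\ref{prop:lip}(a), with domain in $Z_1$. Replace $b_p$ by $b_p-b_p(x_0)$ and put $\xi=d_yb$. Then
\begin{equation}\label{eq:eik}
 g^{ij}(y)\,\xi_i(y,p)\,\xi_j(y,p)=1,\qquad b(y,p_i)=y^i .
\end{equation}
We regard $b$ and the $\xi_i$ as functions of $y$ with values in $\F=C^\infty(Y)$. Estimates in $\F$ are meant in each norm $C^j(Y)$. The map $\xi$ is Lipschitz into $C^0(Y)$, and by Corollary~\ref{cor:vertical} it is bounded in $\F$. By interpolation it is of class $C^{3/4}$ into $\F$, with controlled norms.

The next lemma inverts the symbol of the linearization of \eqref{eq:eik}. Its hypothesis holds by Corollary~\ref{cor:vertical}.

\begin{lemma}\label{lem:symbol}
Fix $y_0$ and write $V_0=V(y_0,\cdot)$ and $\xi_0=\xi(y_0,\cdot)$, so that $V_0$ is a controlled diffeomorphism onto the unit sphere. Define $\Pi u=u-\sum_iu(p_i)\xi_{0,i}$ for $u\in\F$. There are linear operators $L(\omega)$ on $\F$, homogeneous of degree $-1$ in $\omega\in\R^n\setminus0$, such that
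\[
 L(\omega)\big[2i(\omega\cdot V_0)u+f^{ij}\xi_{0,i}\xi_{0,j}\big]=\Pi u
\]
for all $u\in\F$ and all symmetric matrices $f$. For $|\omega|=1$, the norm of $\partial_\omega^\gamma L(\omega)\colon C^{j+|\gamma|+1}\to C^j$ is controlled.
\end{lemma}

\begin{proof}
Use $V_0$ and an orthonormal basis to identify $Y$ with $S^{n-1}$, and take $\omega$ of unit length. The bracket becomes $G(v)=2i\langle\omega,v\rangle u(v)+f(v,v)$. Let $v'$ be the projection of $v$ to $\omega^\perp$.

For any $G$, project its restriction to the equator $S^{n-1}\cap\omega^\perp$ orthogonally in $L^2$ onto the quadratic forms on $\omega^\perp$. Let $Q_\omega G(v)$ be the value of the resulting form at $v'$. With $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, put
\[
 T_\omega G(v)=\frac{G(v)-\vartheta(\langle\omega,v\rangle)\,G(v'/|v'|)}{\langle\omega,v\rangle},\qquad L(\omega)=\frac1{2i}\,\Pi\,T_\omega(1-Q_\omega).
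\]
For $G$ of the above form, $Q_\omega G=f(v',v')$. Hence $(1-Q_\omega)G=\langle\omega,v\rangle(2iu+\ell)$ with $\ell$ linear in $v$, and $T_\omega$ maps this to $2iu+\ell$. Since $\xi_0(p_i)=dy^i$, the operator $\Pi$ annihilates linear functions. This proves the identity.

The operator $T_\omega$ loses one derivative. The family $T_\omega(1-Q_\omega)$ is obtained from a single operator by conjugation with rotations, so each derivative in $\omega$ loses one more.
\end{proof}

\begin{proposition}\label{prop:boot}
Suppose that $\xi\in C^{k+\sigma}(B;\F)$ on a ball $B$ in the chart, with controlled norms, where either $(k,\sigma)=(0,\frac34)$, or $k\ge1$ and $\sigma=\frac12$. Then $g\in C^{k+\sigma}(B)$, and $\xi\in C^{k+3/2}(B';\F)$ on any fixed smaller concentric ball $B'$. These norms are also controlled.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:lip}(b), the map $f\mapsto f^{ij}\xi_i\xi_j$ from symmetric matrices to $L^2(Y)$ is bounded below uniformly in $y$. Solving \eqref{eq:eik} by least squares expresses $g^{-1}(y)$ as a smooth function of $\xi(y,\cdot)$. So $g\in C^{k+\sigma}$.

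Let $|\beta|=k$, $u=\partial^\beta b$ and $f=\partial^\beta g^{-1}$, and fix $y_0\in B'$. We claim that, in $\F$,
\begin{equation}\label{eq:frozen}
 2V_0\cdot\partial u(y)+f(y)(\xi_0,\xi_0)=\mathsf a(y)+O(|y-y_0|^{3/2}),
\end{equation}
where $\mathsf a$ is affine in $y$ with controlled coefficients. For $k=0$, expand \eqref{eq:eik} about $(g^{-1}(y_0),\xi_0)$. The remainder is quadratic in increments of size $|y-y_0|^{3/4}$, which gives the claim. For $k\ge1$, differentiating \eqref{eq:eik} gives
\[
 2V\cdot\partial u+f(\xi,\xi)=H,
\]
where $H$ is a polynomial in the derivatives of $g^{-1}$ and $\xi$ of order less than $k$. Thus $H$, $V$ and $\xi$ are of class $C^{3/2}$, and so is
\[
 2V\cdot\big(\partial u-\partial u(y_0)\big)+\big(f-f(y_0)\big)(\xi,\xi).
\]
Replacing $V,\xi$ by $V_0,\xi_0$ changes this expression by $O(|y-y_0|\cdot|y-y_0|^{1/2})$. This proves \eqref{eq:frozen}.

Choose $\zeta\in C_c^\infty(B)$ equal to $1$ near $\overline{B'}$, and put $G=2V_0\cdot\partial(\zeta u)+\zeta f(\xi_0,\xi_0)$. Then $G-\mathsf a=O(|y-y_0|^{3/2})$ on all of $\R^n$. By Lemma~\ref{lem:symbol}, $L(\omega)\widehat G(\omega)=\Pi\,\widehat{\zeta u}(\omega)$.

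For $\phi\in C_c^\infty(\R^n\setminus0)$, let $\mathcal K$ be the inverse Fourier transform of $\phi L$. As an operator $C^{j+n+3}\to C^j$, the kernel $\mathcal K(z)$ is $O((1+|z|)^{-n-2})$, and its moments of orders $0$ and $1$ vanish. Therefore, for $\lambda\ge1$,
\[
 \phi(-i\partial/\lambda)(\Pi\zeta u)(y_0)=\lambda^{n-1}\int\mathcal K\big(\lambda(y_0-y)\big)\,(G-\mathsf a)(y)\,dy=O(\lambda^{-5/2}).
\]
By the second equation in \eqref{eq:eik}, $u-\Pi u$ is a polynomial in $y$ with controlled coefficients. So the estimate also holds with $\Pi$ removed.

Applying it with $\omega^\gamma\phi$ in place of $\phi$, we find that the Littlewood--Paley piece of $\zeta u$ at frequency $\lambda$ has derivatives of order $|\gamma|\le3$ bounded by $C\lambda^{|\gamma|-5/2}$ on $B'$. Summing over dyadic $\lambda$ gives $u\in C^{5/2}(B';\F)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:reg} and \ref{thm:apriori}]
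By Lemma~\ref{lem:data}(c), Theorem~\ref{thm:reg} reduces to showing that (ii) implies (i). Iterating Proposition~\ref{prop:boot} shows that $g$ and all the functions $b_p$ are smooth in the chart, on the ball of half its radius. Such charts cover $Z_{1/2}$. They are smoothly compatible with each other, because their coordinates are functions $b_p$. They are smoothly compatible with $E$, because a distance-preserving map between smooth Riemannian manifolds is smooth. This proves (i).

A bound on $g$ in $C^{k+2}$ requires finitely many applications of Proposition~\ref{prop:boot}, and each loses finitely many derivatives in $p$. So $\nabla^k\Riem$ is controlled on $Z_{1/2}$. On the rest of $Z$ it is bounded in terms of $E$. This proves Theorem~\ref{thm:apriori}.
\end{proof}

\section{Proofs of the rigidity and stability results}\label{sec:rigproof}

\subsection{Rigidity: proof of Theorem \ref{thm:rigid}}

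By Lemma~\ref{lem:data}(b), $\delta_Z=\delta_{Z^0}$. By \eqref{eq:firstvar}, chords of $Z$ and $Z^0$ with the same endpoints have the same initial vector, final vector and length. Lines containing no chord lie in $E$. So the two scattering relations coincide, and $Z$ is smooth by Theorem~\ref{thm:reg}.

Both spaces are now Hadamard manifolds. Fix $o\in Y$ and consider the diffeomorphism
\[
 \exp^Z_o\circ(\exp_o^{Z^0})^{-1}\colon Z^0\to Z .
\]
By the agreement of the chords, it is the identity on $E$. We may therefore regard the two metrics as simple metrics on the same compact manifold $Z^0_3$, with the same boundary distances. Theorem~\ref{known:rigid} gives an isometry $Z^0_3\to Z_3$ fixing $Y$. It fixes the geodesics normal to $Y$, so it is the identity on $\{0<r\le3\}$. Extend it by the identity. \qed

\subsection{Limits of fillings: proof of Corollary \ref{cor:range} and Theorem \ref{thm:stable}}

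\begin{lemma}\label{lem:ultra}
Let $Z^j$ be fillings, let $\mathcal U$ be a non-principal ultrafilter, and let $Z^\infty$ be the ultralimit of the $Z^j$, based at a point $o\in Y$. Then $Z^\infty$ is a filling, $Z^\infty_3$ is the ultralimit of the $Z^j_3$, and $D_{Z^j}\to D_{Z^\infty}$ uniformly along $\mathcal U$.
\end{lemma}

\begin{proof}
The ultralimit is complete and CAT(0). Its segments are ultralimits of segments, so they extend to ultralimits of lines. The functions $r$ have a $1$-Lipschitz limit. For $x\in E$, the ball of radius $r(x)/3$ about $x$ is the same metric space in every filling. Since the sets $\{a\le r\le a'\}$ with $a>0$ are compact, the subset $\{r>0\}$ of $Z^\infty$ is identified with $E$, and $Z_3^\infty$ is the ultralimit of the $Z_3^j$. The latter have uniformly bounded diameter, so $Z^\infty$ is a filling.

The functions $\delta_{Z^j}$ are equicontinuous. They therefore converge uniformly along $\mathcal U$ to $\delta_{Z^\infty}$, and Lemma~\ref{lem:data}(b) gives the last claim.
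\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
If $D_{Z^j}\to D$ pointwise, then $D=D_{Z^\infty}$ by Lemma~\ref{lem:ultra}, and $Z^\infty$ is smooth by Theorem~\ref{thm:reg}. The converse is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Consider any sequence of fillings with $e(Z^j)\to0$. By Lemma~\ref{lem:ultra} and Theorem~\ref{thm:rigid}, there is an isometry $\iota\colon Z^0\to Z^\infty$ which is the identity on $E$.

(a) In particular $Z^\infty_3$ is compact. Represent the points of a finite $\epsilon$-net of $Z_3^\infty$ by sequences. For $\mathcal U$-almost all $j$, their $j$-th terms have the same mutual distances up to $\epsilon$. They also form a $2\epsilon$-net of $Z_3^j$, since otherwise the omitted points would define a point of $Z^\infty_3$ at distance at least $2\epsilon$ from the net. So a subsequence of $Z^j_3$ converges to $Z^0_3$ in the Gromov--Hausdorff sense. As the sequence was arbitrary, (a) follows.

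(b) Let $k$ be given by Theorem~\ref{known:stable}. Choose $N$ so that Theorem~\ref{thm:apriori} bounds the derivatives of the curvature up to order $k+1$. If the claim fails for some $A$, there are smooth fillings $(Z^j,g_j)$ with $\|\Sc_{Z^j}\|_N\le A$ and $e(Z^j)\to0$, for which the estimate fails with $C=j$.

Put $F_j=\exp_o^{Z^j}\circ(\exp_o^{Z^0})^{-1}$. By Theorem~\ref{thm:apriori} and the Jacobi equation, the metrics $F_j^*g_j$ are bounded in $C^{k+1}$ on compact sets. They are bounded below there, because exponential maps are expanding. The isometry $\iota$ commutes with $\exp_o$, so it is the ultralimit of the maps $F_j$. Hence, along $\mathcal U$, the distance functions of $F_j^*g_j$ converge to that of $g_0$, and $F_j$ converges to the identity locally uniformly on $E$. After passing to a subsequence, $F_j^*g_j\to g_0$ in $C^k$ on compact sets.

On $\{1\le r\le4\}$, the map $F_j$ is an isometry from $F_j^*g_j$ to the fixed metric of $E$. It is therefore bounded in $C^{k+2}$, and converges to the identity in $C^{k+1}$. Interpolating between $F_j$ and the identity on $\{1\le r\le2\}$ gives, for large $j$, diffeomorphisms $\tilde F_j\colon Z_3^0\to Z_3^j$ which fix $Y$ and satisfy $\tilde F_j^*g_j\to g_0$ in $C^k$. Theorem~\ref{known:stable} and Lemma~\ref{lem:data}(b) now give the estimate with a constant independent of $j$. This is a contradiction.
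\end{proof}

\appendix
\section{Background Material}\label{app}

\subsection{CAT(0) spaces}

We use the following facts from \cite[Chapters II.1--II.3]{BH}. In a CAT(0) space, segments are determined by their endpoints, local geodesics are geodesics, and $t\mapsto d(\gamma(t),\gamma'(t))$ is convex for constant speed geodesics $\gamma,\gamma'$. The first variation formula for the distance holds. The midpoint $m$ of $x'$ and $x''$ satisfies
\[
 d(x,m)^2\le\tfrac12d(x,x')^2+\tfrac12d(x,x'')^2-\tfrac14d(x',x'')^2 .
\]
If segments of lengths $\ell,\ell'$ leave a Riemannian point with unit vectors $w,w'$ and end at $x,x'$, then the law of cosines gives
\begin{equation}\label{eq:cos}
 d(x,x')^2\ge(\ell-\ell')^2+\ell\ell'\,|w-w'|^2 .
\end{equation}
Ultralimits of CAT(0) spaces are complete and CAT(0).

\subsection{The localized Pestov identity}

On a smooth Riemannian $n$-manifold, let $\nh$ and $\nv$ be the horizontal and vertical gradients orthogonal to $v$, and let $R$ be the Jacobi operator. If $u$ is a smooth, compactly supported function on the unit sphere bundle whose restriction to each fiber is a spherical harmonic of degree $l$, then
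\begin{equation}\label{eq:pestov}
 (2l+n-1)\|X_+u\|^2-(2l+n-3)\|X_-u\|^2=\|\nh u\|^2-(R\nv u,\nv u);
\end{equation}
see \cite[Section 3]{PSU}. This is the Pestov identity in the form
\[
 ([\Delta,X]u,Xu)=\|\nh u\|^2-(R\nv u,\nv u),
\]
where the vertical Laplacian $\Delta$ has eigenvalue $l(l+n-2)$ in degree $l$.

\subsection{Boundary rigidity of smooth metrics}

Let $(M,g_0)$ be a smooth compact simple manifold of dimension at least two with non-positive sectional curvature. Write $\delta_g$ for the boundary distance function of a metric $g$ on $M$.

\begin{known}[\cite{PU} for $n=2$; {\cite[Corollary 1.2]{SUV}} for $n\ge3$]\label{known:rigid}
If $g$ is a smooth simple metric with $\delta_g=\delta_{g_0}$, then $\psi^*g=g_0$ for a diffeomorphism $\psi$ fixing $\partial M$.
\end{known}

The X-ray transform of $g_0$ is injective on solenoidal $2$-tensors \cite{PSh}. Hence the stability theorem of \cite{SU} applies to $g_0$, and we use it in the following form.

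\begin{known}[{\cite[Theorem 1.8]{SU}}]\label{known:stable}
For every $\mu\in(0,1)$ there are $k$, $C$ and a $C^k$ neighborhood of $g_0$ such that every metric $g$ in this neighborhood satisfies
\[
 \|\psi^*g-g_0\|_{C^2}\le C\sup|\delta_g-\delta_{g_0}|^\mu
\]
for a diffeomorphism $\psi$ fixing $\partial M$.
\end{known}

\end{document}
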